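\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hV}{\widehat V}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\jb}[1]{\langle#1\rangle}
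\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Bogolyubov Dynamics below the Critical Temperature]{Bogolyubov Dynamics below the Critical Temperature: Sharp Time Scale, Resonant Limit and Coherence Time of the Condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long-time dynamics of $N$ mean-field bosons on the three-dimensional torus at temperatures $T\gg1$ up to any fixed fraction of the critical one, so that the number of excitations may be of order $N$. We treat a class of smooth interactions and exclude countably many values of the condensate fraction. We prove that Bogolyubov quasiparticles evolve freely up to a norm error of order $\sqrt{T/N}+|t|T/N$, and that the time scale $N/T$ is sharp. On this scale, which is $N^{1/3}$ at temperatures of critical order, the many-body dynamics converges to a nonlinear four-wave resonant system, and the condensate loses its phase coherence according to an explicit law. The quasiparticle populations of the energy shells, in contrast, stay frozen for all times polynomial in $N$.
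\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ bosons move on the unit torus $\Lambda=\R^3/\Z^3$, with the mean-field Hamiltonian
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N(-\Delta_j)+\frac1N\sum_{i<j}V(x_i-x_j)
\end{equation}
on $L^2_s(\Lambda^N)$. Here $V$ is the periodization of a function on $\R^3$ with Fourier transform $\hV$. Bogolyubov's theory describes this system as a condensate together with non-interacting quasiparticles. We ask how long this description of the dynamics lasts, and what replaces it afterwards.

When almost all particles are condensed, the theory is well established for the spectrum \cite{Sei,LNSS,BPS} and for the dynamics \cite{Hep,GMM,LNS}. The general dynamical bounds grow exponentially in time. On $\R^3$, dispersion can remove this growth \cite{DL,NRS}. On the torus, Benedikter, Boccato and Morellini \cite{BBM} recently used the stationarity of the condensate instead. For a fixed number $m$ of quasiparticles they obtain a norm error $CN^{-1/2}|t|$, and their estimate remains useful for $m\ll N^{1/4}$.

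At a fixed fraction of the critical temperature $T_c\sim N^{2/3}$, however, the number of excitations is of order $N$. Lee and Yang \cite{LY} predicted that Bogolyubov's dispersion relation survives, with the density replaced by the condensate density. Deuchert, Nam and Napi\'orkowski \cite{DNN} justified this for the grand canonical Gibbs state; see also \cite{DNR}. These results are static. Caporaletti, Deuchert and Schlein \cite{CDS} derived the leading-order dynamics of a thermal gas released from a trap, with errors growing faster than exponentially in time. Time correlations in Gibbs states have been related to nonlinear Schr\"odinger flows in \cite{FKSS} and, in two and three dimensions, by Nam, Zhu and Zhu \cite{NZZ}. Those works concern the classical field regime, in which the nonlinearity acts on times of order one. Collision terms near a condensate are obtained as corrections to the quasifree evolution in \cite{CH1,CH2}, and damping rates are computed from the golden rule in \cite{DP}.

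A related physical question is how long a condensate remembers its phase. Kuklov and Birman \cite{KB} and Sinatra, Castin and Witkowska \cite{SCW} argued that, in the canonical ensemble, thermal fluctuations of the quasiparticle populations make the phase spread ballistically. We are not aware of a proof.

In this paper we answer these questions for the canonical ensemble, with no approximation of \eqref{eq:HN}. We obtain an error linear in time in the presence of a macroscopic thermal cloud. We then identify the dynamics on the time scale where this error is of order one, and we compute the decay of the phase coherence. As in \cite{BBM}, stationarity takes the place of dispersion. Here it is the exact Gibbs state that is stationary, and all errors are measured in this state.

\subsection{Second Quantization and the Gibbs State}
Let $\Lambda^*=2\pi\Z^3$, $\Lambda^*_+=\Lambda^*\setminus\{0\}$ and $\jb{x}=1+|x|$. Unless the range $\Lambda^*$ is indicated, momentum sums contain only terms in which all mode indices are nonzero. Let $a_p^*,a_p$ create and annihilate plane waves, and set
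\[
\cN_+=\sum_p a_p^*a_p\;,\qquad \cK=\sum_p p^2a_p^*a_p\;,\qquad \rho_r=\sum_{q\in\Lambda^*}a_q^*a_{q+r}\;.
\]
We extend $H_N$ to Fock space, keeping the coupling $1/N$. On the $n$-particle sector it equals $\cK+\cW+E_n$, where
\[
\cW=\frac1{2N}\sum_{r\ne0}\hV(r)\rho_r^*\rho_r\;,\qquad E_n=\frac{n(n-1)}{2N}\hV(0)-\frac n{2N}\sum_{r\ne0}\hV(r)\;.
\]
Let $\Gamma=e^{-H_N/T}/\tr e^{-H_N/T}$ be the Gibbs state on the $N$-particle sector at temperature $T=T_N$. We write
\[
\omega(A)=\tr(\Gamma A)\;,\qquad \|A\|_\omega=\omega(A^*A)^{1/2}\;,\qquad A(t)=e^{iH_Nt}Ae^{-iH_Nt}\;.
\]
The parameters of the problem are expressed through the ideal gas:
\begin{equation}\label{eq:par}
n_q=\frac1{e^{q^2/T}-1}\;,\qquad N_0=N-\sum_qn_q\;,\qquad g_N=\frac{N_0}N\;,\qquad \eps=\sqrt{\frac T{N_0}}\;.
\end{equation}
The elements of $\mathbb S=\{|p|:p\in\Lambda_+^*\}$ are called \emph{shells}. We assume the following throughout.
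\begin{itemize}
\item[(A1)] $\hV$ is radial, strictly positive, non-increasing in $|p|$, and decays faster than any power.
\item[(A2)] $T\to\infty$ and $g_N\to g\in(0,1]$ as $N\to\infty$.
\item[(A3)] The numbers $4\pi^2$ and $(\ell^4+2g\hV(\ell)\ell^2)^{1/2}$, $\ell\in\mathbb S$, are linearly independent over $\mathbb Q$.
\end{itemize}
Gaussians of any strength satisfy (A1). In (A2), $g=1-\lim(T/T_c)^{3/2}$ with $T_c=4\pi(N/\zeta(3/2))^{2/3}$. In particular
\begin{equation}\label{eq:scales}
\sum_qn_q\le CT^{3/2}\;,\qquad \eps\le CN^{-1/6}\;,\qquad T\le C\eps^{-4}\;.
\end{equation}
For each $V$, (A3) holds for all but countably many $g$. Indeed, the square roots have distinct branch points $g=-\ell^2/(2\hV(\ell))$, so a nontrivial rational combination is a nonzero analytic function of $g>0$. For $g=1$, the same argument applies to all but countably many positive multiples of $V$.

We set
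\begin{equation}\label{eq:ep}
v_p=g_N\hV(p)\;,\qquad e_p=\sqrt{p^4+2v_pp^2}\;,\qquad \gamma_p\pm\sigma_p=(p^2/e_p)^{\pm1/2}\;,
\end{equation}
so that $|\sigma_p|+|\gamma_p-1|\le C\hV(p)$. The quasiparticle amplitudes are the number-conserving operators
\begin{equation}\label{eq:beta}
\beta_p=\frac{\gamma_p\,a_0^*a_p-\sigma_p\,a_{-p}^*a_0}{\sqrt{N_0T}}\;,\qquad p\in\Lambda_+^*\;.
\end{equation}
A fixed mode contains of order $T$ quasiparticles, so $\beta_p$ is of order one.

\subsection{Excitation Hamiltonian}
Let $\sF_+$ be the Fock space over $\ell^2(\Lambda_+^*)$. The unitary map $U_n:L^2_s(\Lambda^n)\to\sF_+^{\le n}$ of \cite{LNSS} deletes the particles of momentum zero. It turns $a_0^*a_p$ into $\sqrt{n-\cN_+}\,a_p$ and leaves $a_p^*a_q$ unchanged for $p,q\neq0$. On $\sF_+$ we define
\begin{equation}\label{eq:Q}
\alpha_p=\frac{a_p}{\sqrt T}\;,\qquad \phi_p=\alpha_p+\alpha_{-p}^*\;,\qquad Q_r(f)=\frac1T\sum_qf(q)\big(a_q^*a_{q+r}-\delta_{r,0}\,n_q\big)\;.
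\end{equation}
Here $r\in\Lambda^*$ and $f$ is bounded; we always take $f(0)=f(-r)=0$. We write $Q_r=Q_r(1)$. For $\iota\in\{0,1\}$ let
\[
R_\iota=\Big(\frac{(N-\iota-\cN_+)_+}{N_0}\Big)^{1/2}=\big(1-\eps^2(Q_0+\iota/T)\big)_+^{1/2}
\]
and, with $|A|^2=A^*A$,
\begin{equation}\label{eq:L}
\cL_\iota=\cK+\frac T2\sum_{r\ne0}v_r\,\big|R_\iota\alpha_r+\alpha_{-r}^*R_\iota+\eps Q_r\big|^2\;.
\end{equation}
This operator is self-adjoint on $\sF_+$. It leaves $\sF_+^{\le N-\iota}$ and each higher sector invariant, and on $\sF_+^{\le N-\iota}$ it equals $U_{N-\iota}(H_N-E_{N-\iota})U_{N-\iota}^*$. We regard $\Gamma$ as a state on $\sF_+$ supported in $\sF_+^{\le N}$. Then $\beta_p=\gamma_pR_0\alpha_p-\sigma_p\alpha_{-p}^*R_0$, which is close to
\begin{equation}\label{eq:Z}
Z_p=\gamma_p\alpha_p-\sigma_p\alpha_{-p}^*\;,\qquad [Z_p,Z_q^*]=T^{-1}\delta_{p,q}\;.
\end{equation}
Thus $1/T$ plays the role of Planck's constant, and $\eps$ is the strength of the nonlinearity.

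\subsection{Resonant System}
Let $z=(z_p)_{p\in\Lambda_+^*}$ be complex variables. \emph{In formulas for functions of $z$, the coefficients \eqref{eq:ep} are evaluated at $g$; in formulas for operators, they are evaluated at $g_N$.} Let $\mu$ be the law of independent centred complex Gaussians with $\E|z_p|^2=1/e_p$, and let $\wick{\,\cdot\,}$ denote Wick ordering with respect to $\mu$. Polynomials depend on finitely many $z_p,\bar z_p$. For a monomial $F$, written in any fixed order, $F(\beta)$ and $F(Z)$ denote the corresponding operator products.

The \emph{charge} of a monomial is the vector $k=(k_\ell)_{\ell\in\mathbb S}$, where $k_\ell$ is the number of factors $z_p$ minus the number of factors $\bar z_p$ with $|p|=\ell$. Its frequency is $\lambda_N(k)=\sum_\ell k_\ell e_\ell$, evaluated at $g_N$. The space $L^2(\mu)$ is the orthogonal sum of the closed spans of the monomials of given charge. Charge zero is called \emph{neutral}.

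In terms of $z$, put $\alpha_p=\gamma_pz_p+\sigma_p\bar z_{-p}$, $\phi_p=\alpha_p+\bar\alpha_{-p}$ and $\pi_r=\sum_q\bar\alpha_q\alpha_{q+r}$. Expanding $\cL_0/T$ in $\eps$ leads to the formal series
\begin{equation}\label{eq:h}
h_2=\sum_pe_p|z_p|^2\;,\qquad h_3=\sum_{r\neq0}v_r\bar\phi_r\pi_r\;,\qquad h_4=\frac12\sum_{r\ne0}v_r\big(|\pi_r|^2-\pi_0|\phi_r|^2\big)\;.
\end{equation}
Let $\{F,G\}=\sum_p(\partial_{z_p}F\,\partial_{\bar z_p}G-\partial_{\bar z_p}F\,\partial_{z_p}G)$. By (A3), there is a unique cubic series $\chi$ with $\{\chi,h_2\}=h_3$; it is written out in \eqref{eq:chi}. We define real coefficients $W$, symmetric in $p_1,p_2$ and in $p_3,p_4$, by
\begin{equation}\label{eq:hres}
h_{\rm res}=\text{neutral part of }\big(h_4-\tfrac12\{\chi,h_3\}\big)=\frac12\sum W_{p_1p_2p_3p_4}\,\bar z_{p_1}\bar z_{p_2}z_{p_3}z_{p_4}\;.
\end{equation}
By momentum conservation, each coefficient is a finite sum. It vanishes unless $p_1+p_2=p_3+p_4$ and $\{|p_1|,|p_2|\}=\{|p_3|,|p_4|\}$. The \emph{resonant system} is
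\begin{equation}\label{eq:res}
i\partial_\tau z_p=X_p(z)\;,\qquad X_p=\nu_pz_p+\sum_{p_2,p_3,p_4}W_{pp_2p_3p_4}\,\wick{\bar z_{p_2}z_{p_3}z_{p_4}}\;.
\end{equation}
The real frequency shifts $\nu_p$ depend only on $V$ and $g$ and are defined in \eqref{eq:nu}. Since $\sum_p|z_p|^2=\infty$ almost surely, the existence of a flow needs a proof. Let $z^K(\tau)$ be the solution of \eqref{eq:res} with all momenta restricted to $|p|\le K$ and initial datum $z$. Let $J_\ell=\sum_{|p|=\ell}|z_p|^2$.

\begin{prop}\label{prop:flow}
The series $X_p$ converges in $L^2(\mu)$, and $X_p\ne\nu_pz_p$. The operator
\[
\sL F=\sum_p\big(X_p\,\partial_{z_p}F-\bar X_p\,\partial_{\bar z_p}F\big)
\]
is essentially self-adjoint on polynomials. It preserves charge and annihilates polynomials in the $J_\ell$. For every $\tau\in\R$, $z_p^K(\tau)$ converges in $L^2(\mu)$ to a limit $z_p(\tau)$ as $K\to\infty$. The limit has law $\mu$, solves \eqref{eq:res} in $L^2(\mu)$, and satisfies $e^{-i\tau\sL}F=F(z(\tau))$ for all $F\in L^2(\mu)$.
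\end{prop}

\subsection{Main Results}
All statements are for $N$ large enough. Constants do not depend on $N$ or $t$.

\begin{thm}[Linear growth and its sharpness]\label{thm:linear}
For every monomial $F$ of charge $k$ there is $C_F$ such that
\begin{equation}\label{eq:linear}
\big\|F(\beta)(t)-e^{-i\lambda_N(k)t}F(\beta)\big\|_\omega\le C_F\big(\eps+\eps^2|t|\big)\qquad\text{for all }t\in\R\;.
\end{equation}
Moreover, for every $p\in\Lambda_+^*$ there is $\kappa_p>0$ such that
\begin{equation}\label{eq:sharp}
\lim_{N\to\infty}\ \inf_{B\in\operatorname{span}\{1,\beta_q,\beta_q^*\,:\,q\in\Lambda_+^*\}}\big\|\beta_p(\tau/\eps^2)-B\big\|_\omega=\kappa_p|\tau|+o(\tau)\qquad\text{as }\tau\to0\;.
\end{equation}
\end{thm}

So no linear evolution of the quasiparticles, however renormalized, is accurate on the time scale $\eps^{-2}=N_0/T$. To describe this scale, set $\widetilde\beta_p(\tau)=e^{ie_pt}\beta_p(t)$ with $t=\tau/\eps^2$. For finitely supported $\xi:\Lambda_+^*\to\mathbb C$, let
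\[
\Phi_N(\xi,\tau)=\sum_p\bar\xi_p\widetilde\beta_p(\tau)+\text{h.c.}\;,\qquad \Phi(\xi,\tau)=2\re\sum_p\bar\xi_pz_p(\tau)\;.
\]
We allow initial states out of equilibrium. A sequence of $N$-particle states $\omega'=\tr(\Gamma'\,\cdot\,)$ is \emph{admissible} if $\sup_N\tr\Gamma'(\log\Gamma'-\log\Gamma)<\infty$, that is, if its free energy exceeds the minimum by $O(T)$.

\begin{thm}[Resonant limit]\label{thm:res}
Let $\omega'$ be admissible, and suppose that $\omega'(e^{i\Phi_N(\xi,0)})$ converges for every $\xi$. Then the limit is the characteristic function of a probability measure $\mu'\ll\mu$. For all $\xi_1,\dots,\xi_n$ and all $\tau_1,\dots,\tau_n\in\R$,
\begin{equation}\label{eq:multi}
\lim_{N\to\infty}\omega'\Big(e^{i\Phi_N(\xi_1,\tau_1)}\cdots e^{i\Phi_N(\xi_n,\tau_n)}\Big)=\int e^{i\sum_j\Phi(\xi_j,\tau_j)}\,d\mu'\;.
\end{equation}
This applies to $\omega'=\omega$ with $\mu'=\mu$. In that case, for all polynomials $F,G$,
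\begin{equation}\label{eq:two}
\lim_{N\to\infty}\omega\big(F(\widetilde\beta(\tau))\,G(\beta)\big)=\E\big[F(z(\tau))\,G(z)\big]\;.
\end{equation}
\end{thm}

\begin{thm}[Coherence time of the condensate]\label{thm:phase}
For every $\tau\in\R$, with $t=\tau N_0/T$,
\begin{equation}\label{eq:phase}
\lim_{N\to\infty}e^{-i\hV(0)t}\,\frac{\omega\big(a_0^*(t)a_0\big)}{N_0}=\prod_{p\in\Lambda_+^*}\Big(1-\frac{i\tau\,g\hV(p)}{p^2+2g\hV(p)}\Big)^{-1}\;.
\end{equation}
The right-hand side decays faster than any power of $\tau$. Moreover, for every sequence $t_N\gg N/T$,
\begin{equation}\label{eq:cesaro}
\lim_{N\to\infty}\frac1{t_N}\int_0^{t_N}\Big|\frac{\omega(a_0^*(t)a_0)}{N_0}\Big|^2dt=0\;.
\end{equation}
\end{thm}

\begin{thm}[Frozen populations]\label{thm:frozen}
Let $\cJ_\ell=\sum_{|p|=\ell}\beta_p^*\beta_p$. For all $\ell\in\mathbb S$ and $m\in\N$,
\begin{equation}\label{eq:frozen}
\|\cJ_\ell(t)-\cJ_\ell\|_\omega\le C_{\ell,m}\big(\eps+N^{-m}|t|\big)\;.
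\end{equation}
For admissible $\omega'$ and $s\in\R$, we have $\sup_{|t|\le N^m}|\omega'(e^{is\cJ_\ell(t)})-\omega'(e^{is\cJ_\ell})|\to0$.
\end{thm}

\begin{rmk}
\begin{itemize}
\item[(i)] Since $\|A\|_\omega$ is the Hilbert--Schmidt norm of $A\Gamma^{1/2}$, \eqref{eq:linear} is a norm approximation for finitely many quasiparticles added to the thermal state. It gives a dynamical meaning to the Lee--Yang dispersion relation. For $T\sim T_c$, the time scale in Theorems~\ref{thm:linear}--\ref{thm:phase} is $N^{1/3}$.
\item[(ii)] The canonical Gibbs state of the ideal gas is admissible, because its relative entropy is at most the expectation of $\cW/T$, which is bounded by \eqref{eq:W0}. The theorems therefore describe a sudden switching on of the interaction. In this case $\int|z_p|^2d\mu'=(\gamma_p^2+\sigma_p^2)/p^2>1/e_p$. By Theorem~\ref{thm:frozen}, the gas does not relax to $\Gamma$ in any polynomial time.
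\item[(iii)] Our assumptions on $V$ are stronger than those of \cite{BBM}, and we need $T\to\infty$, so their theorem is not a special case of ours. We do not treat the critical point $g=0$. We also do not prove that the correlations of \eqref{eq:res} tend to zero as $\tau\to\infty$.
\item[(iv)] Normal forms estimated in $L^2$ of a Gibbs measure were used for classical systems in \cite{Car,BMT}; stationarity also controls the remainders in \cite{LS}. For resonant averaging of classical Schr\"odinger equations see \cite{KM}. Quantum and classical generators are compared in $L^2$ of the Gibbs state in \cite{NZZ}, and our use of correctors follows \cite{Kur}. Lemma~\ref{lem:exp} plays the role of the correlation inequalities of \cite{LNR,DNN}. The proof of Proposition~\ref{prop:flow} combines the logarithmic Lipschitz argument of \cite{Yud} with exponential moment bounds, as in \cite{Cru,AF}.
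\end{itemize}
\end{rmk}

\paragraph{\textbf{Organization of the paper}} Section~\ref{sec:red} deduces the theorems from time-independent statements about the generator. Section~\ref{sec:mom} contains the estimates in the Gibbs state. Section~\ref{sec:corr} constructs the correctors, and Section~\ref{sec:flow} constructs the resonant flow.

\section{Reduction of the Main Results to Generator Estimates}\label{sec:red}

We work in the space of Hilbert--Schmidt operators on $\sF_+$ and write $\Psi=\Gamma^{1/2}$. Define self-adjoint operators $\sD_0,\sD_1$ on this space by
\[
e^{-it\sD_\iota}u=e^{it\cL_\iota}\,u\,e^{-it\cL_0}\;.
\]
Since $\Psi$ commutes with $\cL_0$, we have $A(t)\Psi=e^{-it\sD_0}A\Psi$ for operators $A$ on the $N$-particle space. The first input is static and is proved in Section~\ref{sec:mom}.

\begin{prop}\label{prop:static}
We have $\|R_0-1\|_\omega\le C\eps^2$. For every monomial $F$, we have $\|F(\beta)-F(Z)\|_\omega\le C_F\eps^2$ and $\omega(F(Z))\to\E F$.
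\end{prop}

For Hilbert--Schmidt operators $u_N$ and $u\in L^2(\mu)$, we write $u_N\to u$ if for every $\delta>0$ there is a polynomial $F$ with
\[
\|u-F\|_{L^2(\mu)}<\delta\qquad\text{and}\qquad\limsup_N\|u_N-F(Z)\Psi\|<\delta\;.
\]
By Proposition~\ref{prop:static}, this notion does not depend on the ordering of the factors, and $F(\beta)\Psi\to F$. Linear combinations and inner products of convergent sequences converge. Set
\begin{equation}\label{eq:Y}
Y=\sum_py_p|z_p|^2\;,\qquad y_p=\frac{v_pp^2}{e_p}\;.
\end{equation}
This is the neutral part of $\frac12\sum_rv_r|\phi_r|^2$. The second input is proved in Section~\ref{sec:corr}.

\begin{prop}\label{prop:corr}
Let $F$ be a monomial of charge $k$. In each of the following cases there are vectors $u_N$, in the domain of the operator concerned, with the stated properties.
\begin{itemize}
\item[(a)] $\|u_N-F(\beta)\Psi\|\le C\eps$ and $\|(\sD_0-\lambda_N(k))u_N\|\le C\eps^2$.
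\item[(b)] Given $\iota\in\{0,1\}$: $u_N\to F$ and $\eps^{-2}(\sD_\iota-\lambda_N(k))u_N\to(\sL+\iota Y)F$.
\item[(c)] Given $\ell\in\mathbb S$ and $j,m\in\N$: $\|u_N-\cJ_\ell^j\Psi\|\le C\eps$ and $\|\sD_0u_N\|\le CN^{-m}$.
\end{itemize}
\end{prop}

We pass from generators to groups with a version of the Trotter--Kato theorem.

\begin{lem}\label{lem:TK}
Let $\sA_N$ be self-adjoint on the Hilbert--Schmidt space. Let $\sA$ be self-adjoint on a closed subspace $\mathcal H\subset L^2(\mu)$, with core $\mathcal P$. Suppose that for each $F\in\mathcal P$ there are $F_N\to F$ with $\sA_NF_N\to\sA F$. Then $u_N\to u\in\mathcal H$ implies $e^{i\tau\sA_N}u_N\to e^{i\tau\sA}u$ for all $\tau\in\R$.
\end{lem}

\begin{proof}
Choose $F\in\mathcal P$ with $\|(\sA\pm i)F-u\|<\delta$. Then $\|(\sA_N\pm i)F_N-u_N\|<\delta$ for large $N$. The resolvents are contractions, so $(\sA_N\pm i)^{-1}u_N\to(\sA\pm i)^{-1}u$. By iteration and the Stone--Weierstrass theorem, $f(\sA_N)u_N\to f(\sA)u$ for all $f\in C_0(\R)$. In particular $\|u_N-f(\sA_N)u_N\|\to\|u-f(\sA)u\|$, which is small for a suitable cutoff $f$. It remains to apply the convergence to the function $e^{i\tau x}f(x)$.
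\end{proof}

Polynomials are dense in $L^4(\mu)$. They are therefore a core for multiplication by any real function in $L^4(\mu)$. The same holds for polynomials in one or all of the $J_\ell$, within the space of functions of these variables.

\begin{proof}[Proof of Theorem~\ref{thm:res}]
By Proposition~\ref{prop:flow}, the polynomials of charge $k$ are a core for $\sL$ on the sector of charge $k$. Apply Lemma~\ref{lem:TK} on this sector to $\eps^{-2}(\sD_0-\lambda_N(k))$, using Proposition~\ref{prop:corr}(b). By linearity,
\begin{equation}\label{eq:strong}
F(\widetilde\beta(\tau))\Psi\to e^{-i\tau\sL}F=F(z(\tau))\qquad\text{for every polynomial }F\;.
\end{equation}
Taking inner products gives \eqref{eq:two}.

Next let $\sA_N$ be left multiplication by $\Phi_N(\xi,\tau)$, and let $\sA$ be multiplication by $\Phi(\xi,\tau)$. Since $e^{-i\tau\sL}$ is unitary, the polynomials in $z(\tau)$ are a core for $\sA$. The hypothesis of Lemma~\ref{lem:TK} holds by \eqref{eq:strong}. Hence $u_N\to u$ implies $e^{i\Phi_N(\xi,\tau)}u_N\to e^{i\Phi(\xi,\tau)}u$. Iterating from $\Psi\to1$ gives \eqref{eq:multi} for $\omega'=\omega$.

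Now let $\omega'$ be admissible. Let $B_N$ be the real part of a fixed linear combination of products as in \eqref{eq:multi}, and let $b$ be the corresponding function of $z$. The $B_N$ are uniformly bounded, so the case just proved gives $\omega(e^{B_N})\to\E e^b$. The Gibbs variational principle and the Golden--Thompson inequality give
\begin{equation}\label{eq:entropy}
\omega'(B_N)\le C+\log\omega(e^{B_N})\;,
\end{equation}
where $C$ bounds the relative entropy. Along a free ultrafilter we obtain $\lim\omega'(B_N)\le C+\log\E e^b$. Applied to multiples of $B_N$, this shows that the limit vanishes if $b=0$. The limit is therefore a linear functional $\varphi(b)$.

By the Hahn--Banach theorem, $\varphi$ extends to the real space $L^\infty(\mu)$ with the same convex upper bound. Testing with large multiples of $b\le0$ shows that the extension is positive. For every measurable set $S$ and $s>0$,
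\[
\varphi(1_S)\le s^{-1}\big(C+\log(1+e^s\mu(S))\big)\;,
\]
so $\varphi(1_S)\to0$ as $\mu(S)\to0$. Hence $\varphi$ is given by a probability measure $\mu'\ll\mu$. Its characteristic function is the assumed limit at $\tau=0$. Thus $\mu'$ does not depend on the ultrafilter, and \eqref{eq:multi} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Proposition~\ref{prop:corr}(a) and the inequality
\begin{equation}\label{eq:duh}
\|(e^{-it\sD_0}-e^{-it\lambda})u\|\le|t|\,\|(\sD_0-\lambda)u\|
\end{equation}
give \eqref{eq:linear}. Since $\Gamma$ commutes with the total momentum, the infimum in \eqref{eq:sharp} can be restricted to the span of $\beta_p$ and $\beta_{-p}^*$. By \eqref{eq:strong}, it converges to the distance of $z_p(\tau)$ from the span of $z_p$ and $\bar z_{-p}$. We have $z_p(\tau)=z_p-i\tau X_p+o(\tau)$ in $L^2(\mu)$, and cubic Wick monomials are orthogonal to linear functions. Hence \eqref{eq:sharp} holds with $\kappa_p=\|X_p-\nu_pz_p\|_{L^2(\mu)}>0$.
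\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
Since $U_{N-1}a_0U_N^*=\sqrt{N_0}\,R_0$,
\[
\omega(a_0^*(t)a_0)=N_0\,e^{it(E_N-E_{N-1})}\big\langle R_0\Psi,e^{it\sD_1}R_0\Psi\big\rangle\;.
\]
Here $R_0\Psi\to1$ and $t(E_N-E_{N-1}-\hV(0))=O(|\tau|/T)$. Let $\mathcal H$ be the space of $L^2$ functions of $(J_\ell)_{\ell\in\mathbb S}$. The function $Y$ belongs to it, and $\sL$ annihilates polynomials in the $J_\ell$. By Proposition~\ref{prop:corr}(b), Lemma~\ref{lem:TK} applies with $\sA_N=\eps^{-2}\sD_1$ and $\sA=Y$. The inner product thus converges to
\[
\E e^{i\tau Y}=\prod_p(1-i\tau y_p/e_p)^{-1}\;,
\]
which is \eqref{eq:phase}. Each factor has modulus at most one and is $O(|\tau|^{-1})$, which gives the decay.

The spectral measures $m_N$ of $\sA_N$ in the vector $R_0\Psi$ converge weakly to the law of $Y$, which has no atoms. For any $S\le\eps^2t_N$, the average in \eqref{eq:cesaro} is at most
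\[
\iint\min\Big\{1,\frac2{S|x-x'|}\Big\}\,dm_N(x)\,dm_N(x')\;.
\]
Let $N\to\infty$ and then $S\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frozen}]
Proposition~\ref{prop:corr}(c) and \eqref{eq:duh} give \eqref{eq:frozen}, and the same bound for all powers of $\cJ_\ell$. So for any sequence $|t_N|\le N^m$ we have $\cJ_\ell(t_N)^j\Psi\to J_\ell^j$ for all $j$. Lemma~\ref{lem:TK}, applied to left multiplication by $\cJ_\ell(t_N)$, gives $e^{is\cJ_\ell(t_N)}\Psi\to e^{isJ_\ell}$. Hence $B_N=|e^{is\cJ_\ell(t_N)}-e^{is\cJ_\ell}|^2$ satisfies $0\le B_N\le4$ and $\omega(B_N)\to0$. Applying \eqref{eq:entropy} to large multiples of $B_N$ shows that $\omega'(B_N)\to0$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Error Norm Estimates in the Gibbs State}\label{sec:mom}

The operator $Q_r(f)$ involves all excited particles, and the usual bound by $\cN_+/T$ is of order $T^{1/2}$. We show that it is in fact of order one. Of the assumptions on $V$, this section uses only that $\hV$ is nonnegative, radial and rapidly decaying.

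\subsection{Exponential Moments}
Let $\mathsf p$ and $\mathsf n$ be multiplication by $|q|$ and $n_q$ on $\ell^2(\Lambda_+^*)$. For an operator $A$ on this space, set
\[
Q(A)=T^{-1}\big(\dG(A)-\tr(A\mathsf n)\big)\;,\qquad \tn A=\max\big\{\|\mathsf pA\mathsf p^{-1}\|,\|\mathsf p^{-1}A\mathsf p\|\big\}\;.
\]
This norm is submultiplicative and, by interpolation, dominates $\|A\|$. We have $Q_r(f)=Q(A)$ with $\tn A\le\jb r\|f\|_\infty$.

\begin{lem}\label{lem:exp}
There are $c,C>0$ with the following property. Let $K\ge1$, and let $A$ be self-adjoint with $A_{pq}=0$ unless $|p|,|q|\ge K$. If $\tn A\le c\min\{K^{1/2},T^{1/4}\}$, then $\omega(e^{Q(A)})\le C$.
\end{lem}

\begin{proof}
\emph{Step 1: the partition function.} Let $\mathcal Z_0=\tr_{\sF_+}e^{-\cK/T}$. In the state $e^{-\cK/T}/\mathcal Z_0$, the occupation numbers are independent with means $n_q\le T/q^2$, and $\cN_+$ has variance at most $CT^2$. Since $N_0\gg T$, the event $\cN_+\le N$ has probability at least $1/2$. Conditioning on it gives the canonical ideal gas $\omega_0$. For $r\ne0$,
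\begin{equation}\label{eq:W0}
\omega_0(\rho_r^*\rho_r)=\sum_{q\in\Lambda^*}\omega_0\big(a_{q+r}^*a_{q+r}(a_q^*a_q+1)\big)\le C(T^2+NT+N)\le CNT\;.
\end{equation}
Thus $\omega_0(\cW)\le CT$. The Peierls--Bogolyubov inequality gives $\tr e^{-(\cK+\cW)/T}\ge c\mathcal Z_0$, the trace being over the $N$-particle space.

\emph{Step 2: a trace inequality.} For Hermitian matrices $X$ and $H$,
\begin{equation}\label{eq:trace}
\tr(e^Xe^{-H})\le\sup_{0\le s\le1}\tr\exp\big(X-\re(e^{sX}He^{-sX})\big)\;.
\end{equation}
Indeed, $U(s)=e^{sX}e^{-sH}$ solves $U'=D(s)U$ with $D(s)=X-e^{sX}He^{-sX}$. So $U(1)$ is the limit of the ordered products of $e^{\re D(j/n)/n}e^{i\im D(j/n)/n}$, $j=1,\dots,n$. H\"older's inequality for Schatten norms gives \eqref{eq:trace}.

We apply this with $X=\dG(A)/T$ and $H=(\cK+\cW)/T$, where $A$ is extended by zero on the constant function. We write
\[
\rho_r^*\rho_r=\dG(\cos(r\cdot x))^2+\dG(\sin(r\cdot x))^2\;.
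\]
To work with matrices, compress $A$, $\cos(r\cdot x)$ and $\sin(r\cdot x)$ to momenta $|q|\le L$. The estimates below are uniform in $L$. They pass to the limit $L\to\infty$ at fixed $N$ by strong convergence and Fatou's lemma for the trace.

\emph{Step 3: the conjugated Hamiltonian.} Let $B=sA/T$. Conjugation by $e^{sX}$ maps $\dG(O)$ to $\dG(e^BOe^{-B})$. We have $\|\mathsf p^{-1}\operatorname{ad}_B^n(\mathsf p^2)\mathsf p^{-1}\|\le(2\tn B)^n$, and only even $n$ contribute to the real part. Hence
\[
\re(e^B\mathsf p^2e^{-B})\ge(1-4\tn B^2)\,\mathsf p^2\;.
\]
Let $O$ be one of the cosines or sines, and write $e^BOe^{-B}=O'+iO''$ with $O',O''$ self-adjoint. Then $\|O''\|\le4\|B\|$. Also $O''_{00}=0$, because $B$ annihilates the constant function. Therefore, on the $N$-particle space,
\[
\re\big(\dG(O'+iO'')^2\big)\ge-\dG(O'')^2\ge-C\|B\|^2N(\cN_++1)\;.
\]
Using $0\le\hV\in\ell^1$ and $\cN_+\le\cK$, we conclude that
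\[
\re\big(e^{sX}(\cK+\cW)e^{-sX}\big)\ge(1-\eta)\cK-\eta\;,\qquad \eta=C\tn A^2T^{-2}\le T^{-3/2}\;.
\]

\emph{Step 4: the ideal gas.} Insert this in \eqref{eq:trace} and extend the trace from $\sF_+^{\le N}$ to $\sF_+$. Convexity of $\log\tr\exp$ and the Golden--Thompson inequality give
\[
\omega(e^X)^2\le C\,\frac{\tr_{\sF_+}e^{-(1-2\eta)\cK/T}}{\mathcal Z_0}\cdot\frac{\tr_{\sF_+}(e^{2X}e^{-\cK/T})}{\mathcal Z_0}\;.
\]
The first quotient is at most $e^{C\eta T^{3/2}}\le C$. The second equals $\det(1-D)^{-1}$ with $D=\mathsf n^{1/2}(e^{2A/T}-1)\mathsf n^{1/2}$. For small $c$,
\[
\|D\|_{\rm HS}\le\frac{C\|A\|}T\Big(\sum_{|q|\ge K}n_q^2\Big)^{1/2}\le C\|A\|K^{-1/2}\le\frac12\;.
\]
By \eqref{eq:scales},
\[
-\log\det(1-D)\le\tr D+\|D\|_{\rm HS}^2\le\frac2T\tr(A\mathsf n)+C\|A\|^2T^{-1/2}+1\;.
\]
This proves the lemma.
\end{proof}

\subsection{Tame Operators}
For operators we write $\{A,B\}=T[A,B]$. A \emph{letter} is one of the operators $Z_p$, $Z_p^*$, of size $\jb p$, or an operator
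\[
P_r(f)=\sum_qf(q)\big(Z_q^*Z_{q+r}-\delta_{r,0}\,n_q/T\big)\;,\qquad\|f\|_\infty\le1\;,
\]
of size $\jb r$. A \emph{word} $\fw$ is a finite, possibly empty, product of letters. Its size $|\fw|$ is the product of their sizes. A sequence of operators is \emph{tame} if it has the form $\int\fw\,dm_N(\fw)$, where the $m_N$ are complex measures on words of uniformly bounded length and
\[
\sup_N\int|\fw|^j\,d|m_N|(\fw)<\infty\qquad\text{for all }j\in\N\;.
\]
Tame sequences form a $*$-algebra. The difference $P_r(f)-Q_r(f)$ is a sum over $q$ of quadratic monomials in the modes $\pm q$, $\pm(q+r)$, with coefficients $O(\hV(q)+\hV(q+r))$. The letters $\alpha_p,\alpha_p^*,Q_r(f)$ therefore define the same class.

Tame operators and $\cL_\iota$ preserve the space of smooth vectors with finitely many particles, which contains the eigenvectors of $\cL_0$ in $\sF_+^{\le N}$. All operator identities below hold on this space, as one sees by truncating the momentum sums. Expanding $\Psi$ in eigenvectors gives
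\begin{equation}\label{eq:gen}
\sD_\iota(A\Psi)=\big([A,\cL_0]+(\cL_0-\cL_\iota)A\big)\Psi
\end{equation}
for tame $A$, whenever the right-hand side is Hilbert--Schmidt. We write $E=\cO(\delta)$ if $\|AEB\|_\omega+\|AE^*B\|_\omega\le C_{A,B}\,\delta$ for all tame $A,B$.

\begin{lem}\label{lem:tame}
\begin{itemize}
\item[(a)] A word of length $n$ satisfies $\|\fw\|_\omega\le C_n|\fw|$. In particular, tame operators are $\cO(1)$.
\item[(b)] A product of tame operators and of functions $\psi_N(Q_0)$ with $|\psi_N(x)|\le C\jb x^C$ is $\cO(1)$.
\item[(c)] If $A$ and $B$ are tame, so is $\{A,B\}/\log T$. If $A$ involves only the letters $Z_p,Z_p^*$, then $\{A,B\}$ is tame.
\end{itemize}
\end{lem}

\begin{proof}
(a) We first show by induction on $n$ that $|\omega(Q(A_1)\cdots Q(A_n))|\le C_n\prod_j\tn{A_j}$. We may assume that the $A_j$ are self-adjoint with $\tn{A_j}=1$. By \eqref{eq:scales},
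\[
[Q(A_i),Q(A_j)]=T^{-1}Q([A_i,A_j])+O(T^{-1/2})\;,
\]
with a scalar error. So the product equals its symmetrization up to shorter products. By polarization, the symmetrization is a linear combination of the powers $Q(\sum_j\pm A_j)^n$. These are controlled by Lemma~\ref{lem:exp} with $K=1$.

If $\fw$ is a product of $n$ factors $\alpha_{p_j}$ or $\alpha_{p_j}^*$, then $\fw^*\fw\le\prod_j(a_{p_j}^*a_{p_j}+n)/T$, whose expectation is bounded by the previous step. In a mixed product, move the $\alpha$'s to the left with $[\alpha_p,Q_r(f)]=T^{-1}f(p)\alpha_{p+r}$ and its adjoint, and use the Cauchy--Schwarz inequality. This proves (a) for the letters $\alpha,Q$, and hence for the letters $Z,P$.

(b) A word in $\alpha,Q$ changes $\cN_+$ by a definite bounded amount. The functions of $Q_0$ can thus be moved to the left, with their arguments shifted by $O(1/T)$. There they are bounded by a power of $1+Q_0^2$, and (a) applies.

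(c) By the Leibniz rule it suffices to consider letters. We have $\{Z_p,Z_q^*\}=\delta_{p,q}$, $\{Z_p,P_r(f)\}=f(p)Z_{p+r}$, and
\begin{equation}\label{eq:PP}
\{P_r(f),P_{r'}(f')\}=P_{r+r'}(f'')+\delta_{r+r',0}\sum_qf(q)f'(q+r)\frac{n_q-n_{q+r}}T\;,
\end{equation}
where $f''(q)=f(q)f'(q+r)-f'(q)f(q+r')$. The derivative of $(e^x-1)^{-1}$ is at most $x^{-2}$ in modulus, so
\begin{equation}\label{eq:dn}
\frac{|n_q-n_{q+r}|}T\le\frac{|2q\cdot r+r^2|}{|q|^2|q+r|^2}\le C\jb r^4|q|^{-3}\;.
\end{equation}
Since also $\sum_{|q|>T}n_q\le C$, the scalar in \eqref{eq:PP} is at most $C\jb r^5\log T$.
\end{proof}

\begin{lem}\label{lem:expand}
There are operators $\sH_j$ such that, for every $n\ge1$,
\begin{equation}\label{eq:expand}
\cL_0=T\sum_{j=0}^{n-1}\eps^j\sH_{j+2}+\cO(\eps^{n-4})\;.
\end{equation}
Here $\sH_2=\sum_pe_pZ_p^*Z_p+\mathrm{const}$, all $\sH_j$ with $j\ge3$ are tame, and
\[
\sH_3=\re\sum_{r\ne0}v_r\phi_r^*Q_r\;,\qquad \sH_4=\frac12\sum_{r\ne0}v_r\Big(Q_r^*Q_r-\re\big(\phi_r^*(Q_0\alpha_r+\alpha_{-r}^*Q_0)\big)\Big)\;.
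\]
Moreover,
\begin{equation}\label{eq:diff}
\cL_0-\cL_1=\frac{\eps^2}2\sum_{r\ne0}v_r\phi_r^*\phi_r+\cO(\eps^3)\;.
\end{equation}
\end{lem}

\begin{proof}
On all of $\R$, the function $(1-x)_+^{1/2}$ differs from its Taylor polynomial of degree $n-1$ by at most $C_n|x|^n$. Insert this in \eqref{eq:L} and collect powers of $\eps$. The bounds in Lemma~\ref{lem:tame}(a),(b) are polynomial in $r$, so the remainder is $\cO(T\eps^n)$. By \eqref{eq:scales}, this gives \eqref{eq:expand}. The leading term $\cK/T+\frac12\sum_rv_r\phi_r^*\phi_r$ is diagonalized by \eqref{eq:Z}. The expansion of $\cL_1$ is obtained by replacing $Q_0$ with $Q_0+1/T$. This leaves $\sH_2$ and $\sH_3$ unchanged, lowers $T\sH_4$ by $\frac12\sum_rv_r\phi_r^*\phi_r$, and changes each further $T\sH_j$ by a tame operator.
\end{proof}

Taking $n=7$, we find for tame $A$ that
\begin{equation}\label{eq:comm}
[A,\cL_0]=\{A,\sH_2\}+\eps\{A,\sH_3\}+\eps^2\{A,\sH_4\}+\cO(\eps^3\log T)\;.
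\end{equation}
By \eqref{eq:scales}, $\eps(\log T)^j\to0$ for every $j$.

\subsection{Classical Limit}
\begin{proof}[Proof of Proposition~\ref{prop:static}]
The two norm bounds follow from $|R_0-1|\le\eps^2|Q_0|$ and Lemma~\ref{lem:tame}(b). For the Gaussian limit we use the KMS condition. Let $A,B$ be bounded operators on $\sF_+^{\le N}$, and put $\dot A=[A,\cL_0]$, $\dot B=[B,\cL_0]$. Take an eigenbasis of $\cL_0$, with energies $\epsilon_i$ and Gibbs weights $w_i$, and let $w_{ij}$ be the logarithmic mean of $w_i$ and $w_j$. Then
\[
\omega(\{A,B\})=\sum_{i,j}w_{ij}\dot A_{ij}B_{ji}\;,\qquad |w_{ij}-w_i|\le|w_i-w_j|\le\frac{|\epsilon_i-\epsilon_j|}{2T}(w_i+w_j)\;.
\]
By the Cauchy--Schwarz inequality,
\[
\big|\omega(\{A,B\})-\omega(\dot AB)\big|\le T^{-1}\big(\|\dot A\|_\omega+\|\dot A^*\|_\omega\big)\big(\|\dot B\|_\omega+\|\dot B^*\|_\omega\big)\;.
\]
Apply this to the compressions of $Z_p$ and $F(Z)$ to $\sF_+^{\le N}$. The compressions can be removed, because $1(\cN_+>N)\le|\eps^2Q_0|^n$ is $\cO(\eps^{2n})$ for every $n$. By \eqref{eq:comm}, $[Z_p,\cL_0]=e_pZ_p+\cO(\eps)$ and $[F(Z),\cL_0]=\cO(1)$. Hence
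\[
e_p\,\omega(Z_pF(Z))=\omega(\{Z_p,F(Z)\})+o(1)\;.
\]
Reordering a monomial costs $O(1/T)$. So this relation and its complex conjugate are, in the limit, the Gaussian integration by parts formulas for $\mu$. Induction on the degree gives $\omega(F(Z))\to\E F$.
\end{proof}

The \emph{symbols} of $Z_p$ and $Z_p^*$ are $z_p$ and $\bar z_p$. If $f_N\to f$ pointwise and $\|f_N\|_\infty\le1$, the symbol of $P_r(f_N)$ is
\[
\sum_qf(q)\big(\bar z_qz_{q+r}-\delta_{r,0}|q|^{-2}\big)\;.
\]
This series converges in $L^2(\mu)$, since $\sum_qe_q^{-2}$ and $\sum_q|e_q^{-1}-|q|^{-2}|$ are finite. By hypercontractivity it converges in every $L^j(\mu)$, $j<\infty$.

\begin{lem}\label{lem:symbol}
Let $\fw$ be a word with fixed momenta whose functions $f_N$ converge pointwise. Then $\fw\Psi$ converges to the product of the symbols of its letters. A countable sum $\sum_ic_{i,N}\fw_i$ of such words of bounded length converges term by term, provided that the $c_{i,N}$ converge and $\sum_i|\fw_i|\sup_N|c_{i,N}|<\infty$.
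\end{lem}

\begin{proof}
If all $f_N$ are supported in a fixed ball, the claim follows from Proposition~\ref{prop:static} and $n_q/T\to|q|^{-2}$. For large $K$, Lemma~\ref{lem:exp}, applied to real and imaginary parts, gives
\[
\|P_r(f_N1_{|q|>K})\|_\omega\le C_r(K^{-1/2}+T^{-1/4})\;.
\]
If a word $\fw'$ contains such a letter, move that letter to the right end of $\fw'^*\fw'$. By Lemma~\ref{lem:tame}(c), this costs $O(T^{-1}\log T)$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:tame}(a) then give $\limsup_N\|\fw'\|_\omega^2\le CK^{-1/2}$. Let $K\to\infty$. The statement on sums follows from Lemma~\ref{lem:tame}(a) by dominated convergence.
\end{proof}

\section{Proof of Proposition \ref{prop:corr}}\label{sec:corr}

We begin with the divisors. For $p,q,p+q\neq0$, let $\Delta_{p,q}=e_p+e_q-e_{p+q}$.

\begin{lem}\label{lem:div}
The following bounds hold for large $N$, and hence also at $g$.
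\begin{itemize}
\item[(a)] For $\ell\in\mathbb S$ and $n\in\N$ there is $c>0$ such that $|\lambda_N(k)|\ge c$ whenever $k_\ell\ne0$ and $\|k\|_{\ell^1}\le n$.
\item[(b)] There is $c>0$ such that $|\Delta_{p,q}|\ge c\,(|p\cdot q|+\hV(p)+\hV(q))$ for all $p,q$.
\end{itemize}
\end{lem}

\begin{proof}
Write $e_p=p^2+\delta_p$. Then $p^2\in4\pi^2\Z$ and $0<\delta_p\le v_p$. Moreover $\delta_p/v_p\to1$ as $|p|\to\infty$, uniformly in $N$.

(a) Suppose that $\lambda_N(k^N)\to0$ along a sequence of such charges. Along a subsequence, $k^N$ is the sum of a fixed $k$ with $k_\ell\ne0$ and of a charge whose support escapes to infinity. The frequency of the latter lies in $4\pi^2\Z+o(1)$. So the frequency of $k$ at $g$ lies in $4\pi^2\Z$, contradicting (A3).

(b) We have $\Delta_{p,q}=-2p\cdot q+\delta_p+\delta_q-\delta_{p+q}$. Assume $|p|\le|q|$. Fix $L$ with $L^2\ge2\hV(0)+4$ such that $v_r\le1$ and $\delta_r\ge\frac23v_r$ for $|r|\ge L$.

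Let first $|p|\ge L$ and $p\cdot q=0$. Then $v_{p+q}\le v_q\le v_p$, so $\Delta_{p,q}\ge\frac23(v_p+v_q)-v_q\ge\frac13v_p$.

Let next $|p|\ge L$ and $p\cdot q\ne0$. Then $|\delta_p+\delta_q-\delta_{p+q}|\le|p\cdot q|$. Indeed, the left-hand side is at most $2$ if $|p+q|\ge L$, and otherwise $|p\cdot q|\ge L^2/2$. Hence $|\Delta_{p,q}|\ge|p\cdot q|\ge4\pi^2$.

Finally let $|p|<L$. If $|p+q|=|p|$, then $\Delta_{p,q}=e_q$. Otherwise (a) applies to the shell $|p|$. In both cases $|\Delta_{p,q}|\ge c$, and we combine this with $|\Delta_{p,q}|\ge2|p\cdot q|-C$.
\end{proof}

\subsection{The First Corrector}
Expanding \eqref{eq:h} gives
\[
h_3=\frac12\sum_{p,q}\mathsf c_{p,q}\,\bar z_{p+q}z_pz_q+\frac16\sum_{p,q}\mathsf d_{p,q}\,z_pz_qz_{-p-q}+\text{c.c.}\;,
\]
where, with $\tilde v_p=v_p(\gamma_p+\sigma_p)$ and $s=p+q$,
\begin{align*}
\mathsf c_{p,q}&=\tilde v_p(\gamma_q\gamma_s+\sigma_q\sigma_s)+\tilde v_q(\gamma_p\gamma_s+\sigma_p\sigma_s)+\tilde v_s(\gamma_p\sigma_q+\sigma_p\gamma_q)\;,\\
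\mathsf d_{p,q}&=\tilde v_p(\gamma_q\sigma_s+\sigma_q\gamma_s)+\tilde v_q(\gamma_p\sigma_s+\sigma_p\gamma_s)+\tilde v_s(\gamma_p\sigma_q+\sigma_p\gamma_q)\;.
\end{align*}
Consequently
\begin{equation}\label{eq:chi}
\chi=\Big(\frac12\sum_{p,q}\frac{\mathsf c_{p,q}}{\Delta_{p,q}}\,\bar z_{p+q}z_pz_q+\frac16\sum_{p,q}\frac{\mathsf d_{p,q}}{e_p+e_q+e_{p+q}}\,z_pz_qz_{-p-q}\Big)-\text{c.c.}
\end{equation}
At least two of $|p|,|q|,|s|$ are not smaller than half the largest. With Lemma~\ref{lem:div}(b), we obtain
\begin{equation}\label{eq:vertex}
|\mathsf c_{p,q}|\le C\big(\hV(p)+\hV(q)\big)\;,\quad \Big|\frac{\mathsf c_{p,q}}{\Delta_{p,q}}\Big|\le\frac C{\jb{p\cdot q}}\;,\quad|\mathsf d_{p,q}|\le C\min\{\hV(p/2),\hV(q/2)\}\;.
\end{equation}

In each monomial of $\sH_3$ the three factors commute, since their momenta are nonzero and sum to zero. Hence $\sH_3=h_3(Z)$, with no ordering ambiguity. Fix $p$ and let $S_p=(\partial_{\bar z_p}\chi)(Z)$, that is,
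\[
S_p=-\sum_q\frac{\mathsf c_{p,q}}{\Delta_{p,q}}Z_q^*Z_{q+p}+\frac12\sum_q\frac{\mathsf c_{q,p-q}}{\Delta_{q,p-q}}Z_qZ_{p-q}-\frac12\sum_q\frac{\mathsf d_{p,q}}{e_p+e_q+e_{p+q}}Z_q^*Z_{-p-q}^*\;.
\]
Comparing monomials gives $\{S_p,\sH_2\}=e_pS_p+\{Z_p,\sH_3\}$. The first sum is $P_p(f_p)$ with $|f_p(q)|\le C\jb{p\cdot q}^{-1}$. The other two have rapidly decaying coefficients. So $S_p$ is tame, and \eqref{eq:comm} shows that $\widetilde Z_p=Z_p-\eps S_p$ satisfies
\begin{equation}\label{eq:Ztilde}
[\widetilde Z_p,\cL_0]=e_p\widetilde Z_p+\eps^2\,\Xi_p+\cO(\eps^3\log T)\;,\qquad \Xi_p=\{Z_p,\sH_4\}-\{S_p,\sH_3\}\;.
\end{equation}

The operator $\Xi_p$ is tame, without a logarithm. Indeed, the scalar in \eqref{eq:PP} occurs only in $\{P_p(f_p),P_{-p}(1)\}$. By the first inequality in \eqref{eq:dn} and the bound on $f_p$, its summand is at most $C_p|q|^{-4}$. This scalar is therefore bounded, and it converges as $N\to\infty$. All other coefficients converge because $g_N\to g$, and they decay rapidly, uniformly in $N$. By Lemma~\ref{lem:symbol}, $\Xi_p\Psi$ converges to its symbol $\Xi_p^{\rm cl}$, which depends only on $V$ and $g$. We define
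\begin{equation}\label{eq:nu}
\nu_p=e_p\,\E\big[\bar z_p\,\Xi_p^{\rm cl}\big]\;.
\end{equation}
This number is real, since all coefficients are real.

\begin{lem}\label{lem:X}
The component of $\Xi_p^{\rm cl}$ with the charge of $z_p$ is $X_p$. In particular, the series $X_p$ converges in every $L^j(\mu)$, $j<\infty$.
\end{lem}

\begin{proof}
The function $\Xi_p^{\rm cl}$ is an $L^2$ limit of odd polynomials of degree at most three with momentum $p$. Its first Wiener chaos is thus $\nu_pz_p$ plus a multiple of $\bar z_{-p}$, and the latter has a different charge. Its third chaos is the Wick ordering of the formal series $\{z_p,h_4\}-\{s_p,h_3\}$, where $s_p=\{z_p,\chi\}$. Let $b_p=\{z_p,h_3\}$. The Jacobi identity gives, coefficient by coefficient,
\begin{align*}
\{z_p,\{\chi,h_3\}\}&=\{s_p,h_3\}-\{b_p,\chi\}\;,\\
\{\{s_p,\chi\},h_2\}-e_p\{s_p,\chi\}&=\{s_p,h_3\}+\{b_p,\chi\}\;.
\end{align*}
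The left-hand side of the second line has no component with the charge of $z_p$. In this charge, therefore, $\{s_p,h_3\}$ agrees with $\frac12\{z_p,\{\chi,h_3\}\}$. The cubic series in question is then $\partial_{\bar z_p}h_{\rm res}$, as in \eqref{eq:res}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corr}(a) and (b)]
Part (a) holds with $u_N=F(\widetilde Z)\Psi$, by \eqref{eq:gen}, \eqref{eq:Ztilde} and the Leibniz rule. For the same vectors, \eqref{eq:diff} and Lemma~\ref{lem:symbol} give
\[
\eps^{-2}(\sD_\iota-\lambda_N(k))u_N\to\sum_p\Big(\Xi_p^{\rm cl}\,\partial_{z_p}F-\overline{\Xi_p^{\rm cl}}\,\partial_{\bar z_p}F\Big)+\frac\iota2\sum_rv_r|\phi_r|^2F\;.
\]
By Lemma~\ref{lem:X} and \eqref{eq:Y}, the component of charge $k$ of the limit is $(\sL+\iota Y)F$. Given $\delta>0$, approximate the rest within $\delta$ in $L^2(\mu)$ by a finite sum $\sum_jc_jF_j$ of monomials with charges $k^j\ne k$. By (A3), $\lambda_N(k^j-k)$ has a nonzero limit. Replace $u_N$ with
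\[
u_N-\eps^2\sum_j\frac{c_j}{\lambda_N(k^j-k)}F_j(Z)\Psi\;.
\]
These vectors still converge to $F$. By \eqref{eq:comm} and \eqref{eq:diff}, their images under $\eps^{-2}(\sD_\iota-\lambda_N(k))$ converge to a function within $\delta$ of $(\sL+\iota Y)F$. Letting $\delta\to0$ slowly enough with $N$ proves (b).
\end{proof}

\subsection{Correctors of All Orders}
\begin{proof}[Proof of Proposition~\ref{prop:corr}(c)]
Let $J=\sum_{|p|=\ell}Z_p^*Z_p$. Let $\mathfrak A$ be the class of sequences that become tame after division by a power of $\log T$. By Lemma~\ref{lem:tame}(c), it is closed under brackets. We claim that each $A\in\mathfrak A$ can be written as
\begin{equation}\label{eq:homol}
A=A^0+\{G,\sH_2\}\;,\qquad A^0,G\in\mathfrak A\;,\qquad\{J,A^0\}=0\;,
\end{equation}
with $G$ tame if $A$ is tame.

By splitting the support of $f$, each letter $P_r(f)$ is a sum of three letters on whose monomials $k_\ell$ is constant. We may thus assume that $k_\ell$ is constant on each word of $A$. Let $A^0$ collect the words with $k_\ell=0$. By Lemma~\ref{lem:div}(a), all monomials in the other words have frequency at least $c$ in modulus. Choose $\psi\in L^1(\R)$ with
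\[
\int\psi(t)e^{-i\lambda t}dt=\frac1\lambda\qquad\text{for }|\lambda|\ge c\;.
\]
This is possible because $1/\lambda$ has an extension in $H^1(\R)$. The substitution $\vartheta_t:Z_q\mapsto e^{-ie_qt}Z_q$ maps each word to a word of the same size, up to a phase. Therefore $G=\int\psi(t)\,\vartheta_t(A-A^0)\,dt$ belongs to $\mathfrak A$. It is obtained from $A-A^0$ by dividing each monomial by its frequency, which proves \eqref{eq:homol}.

Consider the formal power series $\sH(x)=\sum_{i\ge0}x^i\sH_{i+2}$. For $i=1,\dots,n-1$ in turn, apply \eqref{eq:homol} to the current coefficient of $x^i$, call the result $G_i$, and transform the series by $\exp(-x^i\{G_i,\cdot\})$. Since $\{G_i,\sH_2\}\in\mathfrak A$, all coefficients of positive order stay in $\mathfrak A$. After step $i$, those of order at most $i$ commute with $J$. The composition $\mathcal T$ of these maps preserves brackets, so
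\[
\{\mathcal T^{-1}J,\sH(x)\}=0\pmod{x^n}\;.
\]
Write $\mathcal T^{-1}J=\sum_ix^iJ^{(i)}$ and set $\widetilde J=\sum_{i<n}\eps^iJ^{(i)}$. All $J^{(i)}$ lie in $\mathfrak A$, and $J^{(1)}=\{G_1,J\}$ is tame. Hence $(\widetilde J-J)/\eps$ is tame. In the bracket of $\widetilde J$ with $\sum_{i<n}\eps^i\sH_{i+2}$, only terms of order at least $\eps^n$ remain, and none of them contains $\sH_2$. With \eqref{eq:expand}, we get $[\widetilde J,\cL_0]=\cO(\eps^{n-4})$. Since $\eps\le CN^{-1/6}$, the vectors $u_N=\widetilde J^j\Psi$ with $n=6m+4$ have the required properties.
\end{proof}

\section{Proof of Proposition \ref{prop:flow}}\label{sec:flow}

The convergence of $X_p$ was shown in Lemma~\ref{lem:X}. To construct the flow, we first remove a part of $h_{\rm res}$ that depends only on the $J_\ell$. The remaining interaction couples modes essentially along lattice planes. The mass of a plane diverges only logarithmically under $\mu$, and this suffices for uniqueness.

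Let $M=\sum_pm_p|z_p|^2$ with $m_p=\gamma_p^2+\sigma_p^2$; this is the neutral part of $\pi_0$. Define $W'$ as in \eqref{eq:hres}, with $h_{\rm res}+YM$ in place of $h_{\rm res}$. Let $w(p)=\jb p^{-4}$.

\begin{lem}\label{lem:W}
If $p_1\notin\{p_3,p_4\}$, then
\begin{equation}\label{eq:Woff}
|W'_{p_1p_2p_3p_4}|\le C\big(w(p_1-p_3)+w(p_1-p_4)\big)\;.
\end{equation}
For $|p|\le|q|$,
\begin{equation}\label{eq:Wdiag}
|W'_{pqpq}|\le C\big(w(p-q)+w(p)\jb{p\cdot q}^{-1}\big)\;.
\end{equation}
\end{lem}

\begin{proof}
By symmetry, assume $|p_1|=|p_3|\le|p_2|=|p_4|$. Put $r=p_1-p_3$, $r'=p_1-p_4$ and $s=p_1+p_2$. Then $|r|\le2|p_1|$, $|r'|\le2|p_2|$, $p_1\cdot p_2=p_3\cdot p_4$ and $r\cdot r'=0$.

In the first term of $h_4$, the momentum transfer is nonzero and equals $\pm r$, $\pm r'$ or $\pm s$. In the last case a factor $\sigma_{p_1}$ or $\sigma_{p_2}$ is present. The neutral part of the second term of $h_4$ is $-YM$, plus monomials with $s=0$ and coefficients $O(\hV(p_1))$. So $h_4+YM$ contributes at most
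\[
C\big(1_{r\ne0}\hV(r)+\hV(r')+\hV(p_1)\hV(s)\big)\;.
\]
In $\{\chi,h_3\}$, the terms with two vertices $\mathsf d$ are $O(\hV(p_2/2))$, and the terms with one vertex $\mathsf d$ are not neutral. For two vertices $\mathsf c$, we use \eqref{eq:vertex} and distinguish the contracted momentum:
\begin{itemize}
\item $s$ gives $O(\hV(p_1)\jb{p_1\cdot p_2}^{-1})$;
\item $\pm r$ occurs only if $r\ne0$, and gives $O(\hV(p_1)+\hV(r))$;
\item $r'$ has the vertices $\mathsf c_{p_4,r'},\mathsf c_{p_2,r'}$, and gives $O(\hV(p_2)+\hV(r'))$;
\item $-r'$ has the vertices $\mathsf c_{p_1,-r'},\mathsf c_{p_3,-r'}$, and gives $O((\hV(p_1)+\hV(r'))\jb{p_1\cdot r'}^{-1})$.
\end{itemize}
Since $\hV(p_1)\le Cw(r)$ and $\hV(p_2/2)\le Cw(r')$, we obtain \eqref{eq:Woff}. For \eqref{eq:Wdiag}, take $r=0$ and use in addition
\[
\jb{p\cdot q}\le\jb p^2\min\{\jb{p+q},\jb{p\cdot(p-q)}\}\;.\qedhere
\]
\end{proof}

Take $q=np$ with $n\to\infty$. By \eqref{eq:Wdiag}, the coefficient of $|z_p|^2|z_q|^2$ in $h_{\rm res}$ tends to $-y_p\ne0$. This proves $X_p\ne\nu_pz_p$.

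\subsection{Truncated Flows}
The truncated system has the real Hamiltonian
\[
h^K=\sum_{|p|\le K}\nu_p|z_p|^2+\frac12\sum_{|p_j|\le K}W_{p_1p_2p_3p_4}\,\wick{\bar z_{p_1}\bar z_{p_2}z_{p_3}z_{p_4}}\;.
\]
As $h^K$ is neutral, its flow conserves every $J_\ell$. The flow is therefore global, and it preserves $\mu$ by Liouville's theorem. Its self-adjoint generator $\sL^K=\{\cdot,h^K\}$ converges to $\sL$ on polynomials. Hence $\sL$ is symmetric, preserves charge, and annihilates polynomials in the $J_\ell$.

The same holds with $W'$ in place of $W$. We denote the corresponding objects by $X_p'$, $\sL'$, $X_p'^K$, $\sL'^K$, and the truncated flow by $\varphi^K_\tau$. We have
\begin{equation}\label{eq:theta}
X_p=X_p'+\theta_{|p|}z_p\;,\qquad\theta_{|p|}=-y_p\wick M-m_p\wick Y+2y_pm_p/e_p\;.
\end{equation}
The $\theta_\ell$ are real functions of $(J_{\ell'})_{\ell'\in\mathbb S}$. Their truncations $\theta_\ell^K$ converge to them in every $L^j(\mu)$, $j<\infty$.

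\begin{lem}\label{lem:lip}
There are $C,\tau_1>0$ such that, for large $K$ and $|\tau|\le\tau_1$,
\[
\Big\|\Big(\sum_{|p|\le K}|X_p'-X_p'^K|^2\Big)^{1/2}\Big\|_{L^4(\mu)}\le C\Big(\frac{\log K}K\Big)^{1/2}\;,\qquad \E\|D\varphi_\tau^K\|_{\ell^2\to\ell^2}^8\le K^{C|\tau|}\;.
\]
\end{lem}

\begin{proof}
An affine plane $\Pi$ contains at most $CL^2$ lattice points with $|q|\le L$, for $L\geq1$. Hence
\begin{equation}\label{eq:plane}
\sum_{q\in\Pi,\ |q|\le K}|q|^{-2}\le C\log K\;,
\end{equation}
uniformly in $\Pi$. By orthogonality of Wick monomials,
\[
\E\sum_{|p|\le K}|X_p'-X_p'^K|^2\le C\sum_{|p_4|>K}|p_4|^{-4}\sum_{|p_1|=|p_3|\le K}|W'_{p_1p_2p_3p_4}|^2\,|p_3|^{-2}\;,
\]
where $p_2=p_3+p_4-p_1$ and $|p_2|=|p_4|$. Fix $p_4$. If we also fix a nonzero value of $p_1-p_3$, or of $p_1-p_4$, then $p_3$ is confined to a plane. By Lemma~\ref{lem:W} and \eqref{eq:plane}, the inner sum is at most $C\log K$. Summing over $p_4$ and using hypercontractivity gives the first bound.

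For the second bound, let
\[
\Theta_K(z)=\max_\Pi\sum_{q\in\Pi,\ |q|\le K}|z_q|^2\;.
\]
It suffices to consider the $O(K^9)$ planes spanned by lattice points in the ball. Since $\E e^{|z_q|^2}=(1-1/e_q)^{-1}$, \eqref{eq:plane} gives $\E e^{\Theta_K}\le K^C$. Thus $\E e^{s\Theta_K}\le K^{Cs}$ for $0\le s\le1$.

Let $\eta$ solve the linearization of the truncated equation along a trajectory $z$. The part of this equation that is complex linear in $\eta$ is given by a Hermitian matrix and preserves the norm. Hence
\[
\Big|\frac d{d\tau}\|\eta\|^2\Big|\le2\sum|W'_{p_1p_2p_3p_4}|\,|\eta_{p_1}\eta_{p_2}z_{p_3}z_{p_4}|\;.
\]
We claim that the right-hand side is at most $C\Theta_K(z)\|\eta\|^2$. For fixed $r=p_1-p_3\ne0$, resonance implies $r\cdot p_3=r\cdot p_2$. By the Cauchy--Schwarz inequality,
\[
\sum_{j\in4\pi^2\Z}\Big(\sum_{r\cdot p_3=j}|\eta_{p_3+r}z_{p_3}|\Big)\Big(\sum_{r\cdot p_2=j}|\eta_{p_2}z_{p_2+r}|\Big)\le\Theta_K\|\eta\|^2\;.
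\]
Since $w\in\ell^1$, this controls the first term of \eqref{eq:Woff}, and the second is symmetric. The first term of \eqref{eq:Wdiag} is controlled by $|z_pz_q|\le\Theta_K$ and Young's inequality. The second is controlled by $|z_p|^2\le\Theta_K$ and $\sum_{|q|\le K}|z_q|^2\jb{p\cdot q}^{-2}\le C\Theta_K$. This proves the claim, and so
\[
\|D\varphi_\tau^K(z)\|\le\exp\Big(C\Big|\int_0^\tau\Theta_K(\varphi_s^K(z))\,ds\Big|\Big)\;.
\]
Jensen's inequality and the invariance of $\mu$ give $\E\|D\varphi_\tau^K\|^8\le\E e^{8C|\tau|\Theta_K}$, which completes the proof.
\end{proof}

\subsection{Essential Self-Adjointness}
Let $F$ be a monomial of charge $k$, and put $\theta=\sum_\ell k_\ell\theta_\ell$, $\theta^K=\sum_\ell k_\ell\theta_\ell^K$. The Hamiltonian of $\varphi^K_\tau$ differs from $h^K$ by a function of the $J_\ell$, whose flow commutes with $\varphi^K_\tau$. So, for large $K$,
\[
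F^K_\tau:=e^{-i\tau\sL^K}F=e^{-i\tau\theta^K}\,F\circ\varphi_\tau^K\;.
\]
This is a smooth function of finitely many variables, of charge $k$. For $|\tau|\le\tau_1$, it lies in the Gaussian Sobolev space $W^{1,4}$ of these variables, by Lemma~\ref{lem:lip}. Polynomials are dense in that space, and $X_p\in L^4(\mu)$. Hence $F_\tau^K$ lies in the domain of the closure of $\sL$, which acts on it as a differential operator. Both $\sL'$ and $\sL'^K$ annihilate $\theta^K$. By \eqref{eq:theta},
\[
(\sL-\sL^K)F_\tau^K=(\theta-\theta^K)F_\tau^K+e^{-i\tau\theta^K}(\sL'-\sL'^K)(F\circ\varphi_\tau^K)\;.
\]
The first term tends to zero in $L^2(\mu)$, uniformly in $\tau$. By the chain rule, H\"older's inequality and Lemma~\ref{lem:lip}, the norm of the second is at most
\[
C\,\|\nabla F\|_{L^8(\mu)}\,K^{C|\tau|}\,(K^{-1}\log K)^{1/2}\;.
\]
Thus there is $\tau_0>0$, independent of $F$, such that $(\sL-\sL^K)F_\tau^K\to0$ uniformly for $|\tau|\le\tau_0$. By linearity, this holds for every polynomial $F$.

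Suppose that $\sL^*u=\pm iu$. The function $f_K(\tau)=\langle u,F_\tau^K\rangle$ then satisfies $f_K'=\mp f_K+o(1)$ on $[-\tau_0,\tau_0]$, and $|f_K|\le\|u\|\|F\|$. Letting $K\to\infty$ gives
\[
e^{\tau_0}|\langle u,F\rangle|\le\|u\|\,\|F\|
\]
for all polynomials $F$. By density, $u=0$. Hence $\sL$ is essentially self-adjoint.

Since $\sL^K\to\sL$ on a core, $e^{-i\tau\sL^K}\to e^{-i\tau\sL}$ strongly for every $\tau\in\R$. In particular $z_p^K(\tau)\to z_p(\tau):=e^{-i\tau\sL}z_p$, and $z(\tau)$ has law $\mu$. Passing to the limit in $e^{-i\tau\sL^K}F=F(z^K(\tau))$ gives $e^{-i\tau\sL}F=F(z(\tau))$ for polynomials. Both sides are isometries, so this extends to all $F\in L^2(\mu)$. Finally, $i\partial_\tau z_p(\tau)=e^{-i\tau\sL}X_p=X_p(z(\tau))$. This completes the proof of Proposition~\ref{prop:flow}.\qed

\end{document}
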